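\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

\title{An O'Nan--Scott theorem for subfactors\\ and $\alpha$-induction}
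\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a structure theorem for all maximal subfactors with finite
index and finite depth, parallel to the O'Nan--Scott theorem on
primitive permutation groups. Up to duality, either such a subfactor
comes from a finite group, or its standard invariant consists of the
fixed points of a finite group acting on a product of mutually conjugate
pieces. Each piece arises from $\alpha$-induction for a single simple
braided fusion category, or from a cycle of Longo--Rehren $Q$-systems of
such a category. We deduce an analogue of Burnside's theorem on doubly
transitive groups, valid for $2$-supertransitive finite depth subfactors
apart from two values of the index.
\end{abstract}

\section{Introduction}

In the theory founded by Jones \cite{J}, an irreducible subfactor
generalizes a transitive action of a group, and intermediate subfactors
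\cite{B}, \cite{W} generalize systems of imprimitivity. The counterpart
of a primitive permutation group is a \emph{maximal} subfactor, that is,
an irreducible subfactor $N\subsetneq M$ with no proper intermediate
subfactor. Every irreducible subfactor with finite index and finite
depth is a composition of maximal ones. For finite groups, the
O'Nan--Scott theorem \cite{AS}, \cite{LPS} says that a primitive group
is affine, or is almost simple, or is made from one simple group by
diagonal and product constructions. Intermediate subfactors have been
studied in the light of finite group theory in \cite{X}, \cite{GX}, and
subfactors of small index have been classified \cite{JMS}, but we know
of no such structure theorem for subfactors in the literature.

We prove one here for all maximal subfactors with finite index and
finite depth (Theorem \ref{main}). The role of a simple group is played
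by a simple braided fusion category $\Sc$. Such a subfactor, or its
dual, is of one of four types: group, almost simple, diagonal or
product. In the almost simple case, the even part is obtained by a
finite group equivariantization from one of the categories produced from
$\Sc$ by $\alpha$-induction \cite{LR}, \cite{BEK}. These are the
categories whose relative Drinfeld commutants Kawahigashi computed in
\cite{K} for modular $\Sc$. The other two new types are built from $\Sc$
by product and Longo--Rehren constructions. As an application, a
$2$-supertransitive finite depth subfactor is of group type or almost
simple, unless its index is $(5+\sqrt5)/2$ or $4+2\sqrt2$. In
particular, the problem of bounding the supertransitivity of finite
depth subfactors with index above $4$ reduces to the almost simple case.
As in group theory, that case is the end point of the reduction, and we
do not classify it. Nor do we decide in general which diagonal and
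product data give maximal subfactors.

Our method is to let subcategories of the Drinfeld center act as normal
subgroups do, each of them producing an intermediate subfactor. It rests
on Izumi's Galois correspondence \cite{I}, in the form given to it in
\cite{DMNO} through relative Drinfeld commutants. We also use the core
of a braided category \cite{DGNO} and the factorization theory of
\cite{M2}, \cite{DNO}. For background, see \cite{EK} on subfactors and
\cite{EGNO} on tensor categories.

\section{The relative Drinfeld commutant and intermediate subfactors}

All fusion categories are unitary, and a subcategory means a full fusion
subcategory. We write $\langle X\rangle$ for the subcategory generated
by an object $X$, and $F(\Sc)$ for the one generated by the image of
$\Sc$ under a tensor functor $F$.

Let $N\subsetneq M$ be an irreducible subfactor of type III with finite
index and finite depth, and let $\iota$ be the inclusion map. Put
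$\theta=\bar\iota\iota$, $\gamma=\iota\bar\iota$,
$\C=\langle\theta\rangle$ and $\D=\langle\gamma\rangle$. A solution
$(r,\bar r)$ of the conjugate equations makes $\theta$ a $Q$-system with
unit $r:\one\to\theta$ and multiplication
$\mu=1\otimes\bar r^*\otimes1$. It is \emph{connected}, which means
$\dim\Hom(\one,\theta)=1$. We call $(\C,\theta)$ the standard invariant
and $(\D,\gamma)$ its dual. Every connected $Q$-system $\theta\ne\one$
generating a fusion category arises in this way. A connected separable
algebra is simple as a module over itself, so a unital homomorphism from
it to a non-zero algebra is injective.

The intermediate subfactors correspond bijectively to the (unital)
subalgebras of $\theta$, and also to those of $\gamma$. Here we use
\cite{B} and the result of \cite[Section 4]{L} that a $2$-box projection
$p$ is a biprojection whenever the support of $p*p$ lies under $p$. In
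particular, all these subalgebras are $Q$-systems. For a subcategory
$\X\subset\C$, the largest subobject $\theta\cap\X$ of $\theta$ lying in
$\X$ is a subalgebra.

An action of a finite group $G$ on $(\C,\theta)$ is an action on $\C$
together with an equivariant structure on the $Q$-system $\theta$. It
gives an action on the planar algebra, and so on $(\D,\gamma)$. We say
that $(\C,\theta)$ is \emph{$G$-maximal} if $\one$ and $\theta$ are the
only $G$-invariant subalgebras of $\theta$. This condition is unchanged
by passing to the dual.

Let $\Z$ be the Drinfeld center of the multi-fusion category generated
by $\iota$ and $\bar\iota$. An object $W\in\Z$ consists of
$F_N(W)\in\C$, $F_M(W)\in\D$ and a half-braiding $e_W$. This modular
category is the Drinfeld center of both $\C$ and $\D$ \cite{M1},
\cite{KZ}. We write $\Sc^\perp$ for the centralizer of a subcategory
$\Sc\subset\Z$. By \cite{M2}, we have $\Sc^{\perp\perp}=\Sc$ and
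$(\Sc\vee\R)^\perp=\Sc^\perp\cap\R^\perp$. Every statement below has a
dual, in which $N,\C,\theta$ are exchanged with $M,\D,\gamma$.

\begin{definition}
A subcategory $\Sc\subset\Z$ \emph{condenses in} $\C$ if
$\Hom(F_N(W),\one)\ne0$ for some simple object $W\ne\one$ of $\Sc$.
Equivalently, $F_N$ is not fully faithful on $\Sc$.
\end{definition}

We say that $f:F_N(W)\to\one$ \emph{commutes} with $X\in\C$ if
$(1_X\otimes f)e_W(X)=f\otimes1_X$. The objects with which $f$ commutes
form a subcategory, which is $\C$ exactly when $f$ is a morphism in
$\Z$. For $\X\subset\C$, let $\X'\cap\C$ be the relative Drinfeld
commutant, the fusion category of objects of $\C$ with a half-braiding
with respect to $\X$ \cite{K}. Let $\Psi_\X:\Z\to\X'\cap\C$ be the
forgetful functor. Then $\Hom(\Psi_\X(W),\one)$ consists of the $f$
commuting with $\X$. We quote two facts.

\medskip
(A) \cite[Lemma 3.5]{DMNO} On a subcategory $\Sc\subset\Z$, the functor
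$W\mapsto\Hom(F_N(W),\one)$ is represented by a connected commutative
separable algebra $A\in\Sc$, and the canonical map $F_N(A)\to\one$ is an
algebra homomorphism. The functor $F_N:\Sc\to F_N(\Sc)$ is the free
module functor onto the category $\Sc_A$ of $A$-modules, which has
dimension $\dim\Sc/d(A)$.

(B) \cite[Theorem 4.10]{DMNO} The sum of
$d(W)\dim\Hom(\Psi_\X(W),\one)$ over the simple objects $W\in\Z$ is
$\dim\C/\dim\X$. Hence for $\X\subsetneq\Y$ there are a simple $W$ and a
morphism $f:F_N(W)\to\one$ commuting with $\X$ but not with $\Y$.
\medskip

The category $\Sc_A$ in (A) is the one generated by the $\alpha$-induced
objects $\alpha^+_\lambda$, $\lambda\in\Sc$, for the commutative
$Q$-system $A$. It is denoted by $\D^+$ in \cite{K}.

\begin{lemma}\label{perp}
Let $W\in\Z$ be simple, $0\ne f\in\Hom(F_N(W),\one)$ and $V\in\Z$. Then
$f$ commutes with $F_N(V)$ if and only if $V$ centralizes $W$.
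Consequently, $F_N(\Sc)=\C$ if and only if $\Sc^\perp$ does not condense
in $\C$.
\end{lemma}

\begin{proof}
Naturality of $e_V$ gives $(f\otimes1)e_V(F_N(W))=1\otimes f$. So $f$
commutes with $F_N(V)$ if and only if $(f\otimes1)F_N(g)=0$, where $g$
is the double braiding on $W\otimes V$ minus the identity. Let $I$ be
the right adjoint of $F_N$. Then $f$ corresponds to a monomorphism
$\tilde f:W\to I(\one)$. Since $I(F_N(V))\cong I(\one)\otimes V$, the
morphism $(f\otimes1)F_N(g)$ corresponds to $(\tilde f\otimes1)g$, and
this vanishes only for $g=0$. The last assertion follows from the first
and (B).
\end{proof}

We now attach an intermediate subfactor to a subcategory of $\Z$. For
$W\in\Z$ and $f\in\Hom(F_M(W),\one)$, put
\[
\hat f=(1_{\bar\iota}\otimes f\otimes1_\iota)
(e_W(\bar\iota)\otimes1_\iota)(1\otimes r):F_N(W)\to\theta .
\]
(This is the usual map from the full center of $\theta$ to $\theta$.)
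The conjugate equations and the naturality of $e_W$ give
\begin{equation}\label{comm}
\mu(\hat f\otimes1_\theta)
=(1_{\bar\iota}\otimes f\otimes1_\iota)(e_W(\bar\iota)\otimes1_\iota)
=\mu(1_\theta\otimes\hat f)e_W(\theta).
\end{equation}
The first equality implies
$\mu(\hat f\otimes\hat g)=\widehat{f\otimes g}$. Thus the sum
$\theta[\Sc]$ of the images of all the $\hat f$ with $W\in\Sc$ is a
subalgebra of $\theta$. It lies in $F_N(\Sc)$.

\begin{lemma}\label{nontriv}
If $\Sc$ condenses in $\D$, then $\theta[\Sc]\ne\one$.
\end{lemma}

\begin{proof}
Take a simple $W\ne\one$ in $\Sc$ and $0\ne f:F_M(W)\to\one$. If
$\theta[\Sc]=\one$, then $\hat f=rf'$ for some $f':F_N(W)\to\one$, and
\eqref{comm} gives
$(1_{\bar\iota}\otimes f)e_W(\bar\iota)=f'\otimes1_{\bar\iota}$. Taking
mates gives the corresponding identity for $\iota$. Since $\iota$ and
$\bar\iota$ generate, the pair $(f',f)$ is a non-zero morphism
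$W\to\one$ in $\Z$. This is a contradiction.
\end{proof}

The following takes the place of the fact that a non-trivial normal
subgroup of a primitive group is transitive.

\begin{proposition}\label{key}
Suppose that $(\C,\theta)$ is $G$-maximal.

(1) We have $\theta\cap\X=\one$ for every $G$-stable subcategory
$\X\subsetneq\C$.

(2) If a $G$-stable subcategory $\Sc\subset\Z$ condenses in $\D$, then
$F_N(\Sc)=\C$, and $\Sc^\perp$ does not condense in $\C$.
\end{proposition}

\begin{proof}
The subalgebras $\theta\cap\X$ and $\theta[\Sc]$ are $G$-invariant.
Since $\theta$ generates $\C$, we get (1). In (2), Lemma \ref{nontriv}
gives $\theta[\Sc]=\theta$, so $\theta\in F_N(\Sc)$. Now apply Lemma
\ref{perp}.
\end{proof}

\section{The simple factors of the Drinfeld center}

We first separate the part of a maximal subfactor which comes from a
finite group. Recall that a symmetric fusion category is Tannakian, that
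is, of the form $\Rep(G)$, exactly when all its twists are $1$. If it
has no non-trivial Tannakian subcategory, then it is $\Vect$ or $\sVec$
\cite[Section 2.12]{DGNO}.

\begin{proposition}\label{core}
Let $N\subset M$ be maximal, and suppose that neither $\C$ nor $\D$ is
equivalent to the representation category of a finite group. Let
$\E=\Rep(G)$ be a maximal Tannakian subcategory of $\Z$. Then
$(\C,\theta)$ is the $G$-equivariantization of a $G$-maximal standard
invariant $(\tilde\C,\tilde\theta)$, and the center of $\tilde\C$ has no
non-trivial $G$-stable Tannakian subcategory.
\end{proposition}

\begin{proof}
A connected commutative separable algebra in $\Rep(G)$ is the algebra of
functions on some $G/H$, and its category of modules is $\Rep(H)$. By
(A) and the hypothesis, we therefore have $F_N(\E)\ne\C$ and
$F_M(\E)\ne\D$. Proposition \ref{key} for the trivial group and its dual
show that $F_N$ is fully faithful on $\E$ and that
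$\theta\cap F_N(\E)=\one$.

Let $\tilde\C$ be the de-equivariantization of $\C$ by $\E$, the
category of modules over the algebra $R\in\E$ of functions on $G$. Then
$\C=\tilde\C^G$, and the $G$-equivariantization of the center of
$\tilde\C$ is $\E^\perp$ \cite[Proposition 2.10]{ENO},
\cite[Section 4]{DGNO}. The image $\tilde\theta$ of $\theta$ generates
$\tilde\C$. It is connected, because
$\Hom(\one,\tilde\theta)=\Hom(\one,\theta\otimes F_N(R))$ is
one-dimensional. Its $G$-invariant subalgebras are the subalgebras of
$\theta$. Finally, a non-trivial $G$-stable Tannakian subcategory of the
center of $\tilde\C$ would equivariantize to a Tannakian subcategory of
$\Z$ strictly containing $\E$.
\end{proof}

From here until Theorem \ref{main}, we drop the tildes and assume the
following.
\begin{quote}
$(*)$ The pair $(\C,\theta)$ is $G$-maximal, and $\Z$ has no non-trivial
$G$-stable Tannakian subcategory.
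\end{quote}
Let $\V$ be the subcategory generated by the invertible objects of $\Z$.
Put $\K=\V^\perp$ and $\T=\V\cap\K$. All three are $G$-stable.

\begin{lemma}\label{basic}
(1) The category $\T$ is $\Vect$ or $\sVec$.

(2) The category $\V$ condenses in neither $\C$ nor $\D$. We have
$F_N(\K)=\C$, $F_M(\K)=\D$ and $\K\ne\T$.

(3) If $\T\subset\Sc\subset\K$, then $\Sc\cap\Sc^\perp=\T$.
\end{lemma}

\begin{proof}
(1) The category $\T$ is symmetric, and its objects with twist $1$ form
a $G$-stable Tannakian subcategory.

(2) The category $\C$ is not pointed. Indeed, if it were pointed with
group $K$, then the objects $W$ such that $F_N(W)$ is a multiple of
$\one$ would form a non-trivial $G$-stable Tannakian subcategory
$\Rep(K)$. Likewise $\D$ is not pointed. Proposition \ref{key} (2) now
shows that $\V$ condenses on neither side, and Lemma \ref{perp} gives
the rest.

(3) Suppose that $\K$ has a non-trivial Tannakian subcategory. A minimal
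one is $\Rep(H)$ for a simple group $H$, and $H$ is non-abelian by (1).
Two distinct minimal ones $\E_1=\Rep(H_1)$ and $\E_2$ intersect
trivially. So for simple objects $X\in\E_1$ and $Y\in\E_2$, the object
$X\otimes Y$ is simple, and the double braiding on it is a scalar. For
fixed $Y$, these scalars form a tensor automorphism of the identity
functor of $\E_1$. This is a central element of $H_1$, so it is trivial.
Hence the minimal Tannakian subcategories of $\K$ centralize one
another, and they generate a $G$-stable Tannakian subcategory. This
contradicts $(*)$.

Thus the symmetric category $\Sc\cap\Sc^\perp$ is $\Vect$ or $\sVec$. It
is pointed, so it is contained in $\T$. It contains $\T$ because
$\T\subset\K^\perp$.
\end{proof}

\begin{definition}
A braided fusion category $\Sc$ is \emph{simple} if its symmetric center
$\T$ is $\Vect$ or $\sVec$, all its invertible objects lie in $\T$,
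$\Sc\ne\T$, and no subcategory lies strictly between $\T$ and $\Sc$.
\end{definition}

Let $\B_j$, $j\in J$, be the subcategories of $\K$ which are minimal
among those strictly containing $\T$. They are simple by Lemma
\ref{basic}, and $G$ permutes them. For $I\subset J$, let $\B_I$ be the
subcategory generated by $\T$ and the $\B_j$ with $j\in I$. The next
lemma is the prime factorization of \cite{M2}, \cite{DNO}. We include a
proof in the form we need.

\begin{lemma}\label{factor}
(1) Let $\T\subset\Sc\subset\R\subset\K$. Then
$\R=\Sc\vee(\Sc^\perp\cap\R)$, and $X\otimes Y$ is simple for all simple
objects $X\in\Sc$ and $Y\in\Sc^\perp$.

(2) The $\B_j$ centralize one another. The map $I\mapsto\B_I$ is a
bijection onto the subcategories between $\T$ and $\K$, and
$\B_I^\perp\cap\K=\B_{J\setminus I}$.
\end{lemma}

\begin{proof}
(1) By Lemma \ref{basic} (3), we have $\Sc\vee\Sc^\perp=\T^\perp$, which
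contains $\R$. So a simple object $Z\in\R$ is contained in some
$X\otimes Y$ with $X\in\Sc$ and $Y\in\Sc^\perp$ simple, and then
$Y\subset\bar X\otimes Z$ lies in $\R$.

If $\T=\sVec$, let $\psi$ be its non-trivial simple object. Tensoring
with $\psi$ changes the sign of the twist of $X$, so
$\psi\not\subset\bar X\otimes X$. In either case $\one$ is the only
common simple summand of $\bar X\otimes X$ and $Y\otimes\bar Y$. Hence
$X\otimes Y$ is simple.

(2) Let $i\ne j$. Write a simple object $Z\in\B_j$ as $X\otimes Y$ with
$X\in\B_i$ and $Y\in\B_i^\perp$. Then
$X\otimes\bar X\subset Z\otimes\bar Z$ lies in $\B_i\cap\B_j=\T$, so
$X\otimes\bar X=\one$. Thus $X\in\T$ and $Z\in\B_i^\perp$.

Surjectivity of $I\mapsto\B_I$ follows from (1) by induction on the
dimension. Since $\B_j$ is not symmetric, we have $\B_j\subset\B_I$ only
for $j\in I$, and $\B_j\subset\B_I^\perp$ only for $j\notin I$. This
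gives the remaining assertions.
\end{proof}

Thus $\B_I$ is the Deligne product of the $\B_j$, $j\in I$, taken over
$\T$. The following lemma is in the spirit of the description of
commutative algebras in a Deligne product in \cite{DNO}.

\begin{lemma}\label{match}
Suppose that no $\B_j$ condenses in $\C$. Then there is an involution
$\sigma_N$ of $J$ without fixed points such that $F_N(\B_i)=F_N(\B_j)$
exactly when $i\in\{j,\sigma_Nj\}$. The resulting tensor equivalence
$\B_j\to\B_{\sigma_Nj}$ reverses the braiding. If $I$ contains exactly
one element of each pair $\{j,\sigma_Nj\}$, then $F_N:\B_I\to\C$ is an
equivalence.
\end{lemma}

\begin{proof}
Write $F=F_N$. Choose $I$ maximal such that $\B_I$ does not condense in
$\C$, and let $j\notin I$. There are simple objects $X\in\B_j$ and
$Y\in\B_I$ with $X\otimes Y\ne\one$ and $F(X)\cong F(\bar Y)$. We have
$X\notin\T$, since otherwise $X\otimes Y\in\B_I$. So the subcategory of
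the objects of $\B_j$ mapped into $F(\B_I)$ strictly contains $\T$, and
it equals $\B_j$. Therefore $F(\B_I)=F(\K)=\C$, and $F:\B_I\to\C$ is an
equivalence. By Lemma \ref{factor}, each $F(\B_j)$, $j\in J$, equals
$F(\B_i)$ for a unique $i\in I$. This divides $J$ into classes.

No class is a singleton. To see this, note that the simple objects of
$\B_j\vee\V$ have the form $X\otimes g$ with $X\in\B_j$ simple and $g$
invertible. If $F(X\otimes g)$ contains $\one$, then the simple object
$F(X)$ is invertible, so $X\otimes g\in\V$ and hence $X\otimes g=\one$.
Thus $\B_j\vee\V$ does not condense in $\C$. Its centralizer is
$\B_{J\setminus\{j\}}$, so $F(\B_{J\setminus\{j\}})=\C$ by Lemma
\ref{perp}. This is impossible if $\{j\}$ is a class.

Let $i\ne j$ be in the same class. For $W\in\B_i$ and $V\in\B_j$, we
have $e_W(F(V))=e_V(F(W))^{-1}$. So the braidings which $\B_i$ and
$\B_j$ induce on their common image are reverse to each other. Three
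elements in one class would then force $\B_j$ to be symmetric. Hence the
classes are pairs. For any other set $I'$ of representatives, we have
$F(\B_{I'})=\C$ and $\dim\B_{I'}=\dim\B_I$, so $F$ is an equivalence on
$\B_{I'}$ by (A).
\end{proof}

\section{The structure of maximal subfactors}

We define the constructions that appear in the theorem.

\begin{definition}
A connected $Q$-system $\theta\in\C$ is the \emph{product} of
subalgebras $\theta_a\in\C_a\subset\C$, $1\le a\le k$, if the following
holds. There is a unitary tensor functor
$\Phi:\C_1\boxtimes\dots\boxtimes\C_k\to\C$ extending the inclusions,
and the multiplication gives an isomorphism of algebras
$\Phi(\theta_1\boxtimes\dots\boxtimes\theta_k)\cong\theta$.
\end{definition}

In this case the index is the product of the $k$ indices, and the planar
algebra of $\theta$ contains the tensor product of those of the
$\theta_a$.

Let $\Sc$ be a simple braided category with symmetric center $\T$, and
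let $m\ge2$. Let $\Sc^{(m)}$ be the Deligne product over $\T$ of $m$
copies $\Sc_i$ of $\Sc$, $i\in\mathbb{Z}/m$, which we call its legs. The
braiding of $\Sc^{(m)}$ and its reverse give mutually centralizing
subcategories $\Sc_i^+$ and $\Sc_i^-$ of the center of $\Sc^{(m)}$. A
braided equivalence $\phi_i:\Sc_i\to\Sc_{i+1}$ determines the
commutative Longo--Rehren $Q$-system \cite{LR}
\[
A_i=\bigoplus_X\bar X^-\otimes\phi_i(X)^+\ \in\ \Sc_i^-\vee\Sc_{i+1}^+,
\]
where $X$ runs over the simple objects of $\Sc_i$ modulo tensoring with
$\T$. The algebra in $\Sc^{(m)}$ underlying
$A_1\otimes\dots\otimes A_m$ is called a \emph{cyclic product}.

\begin{definition}
Let $\theta_1$ be a connected $Q$-system in $\C_1$ which generates
$\C_1$ together with the image of $\T$.

(1) The pair $(\C_1,\theta_1)$ is of \emph{simple type} over $\Sc$ if
$\C_1=\Sc_A$ for a connected commutative $Q$-system $A\in\Sc$, possibly
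$A=\one$.

(2) It is of \emph{diagonal type} over $\Sc$ if $\C_1=\Sc^{(m)}$ for
some $m\ge2$ and $\theta_1$ is a quotient algebra of a cyclic product.
\end{definition}

We keep the assumption $(*)$. The next proposition is the main step.

\begin{proposition}\label{product}
Let $\R_1,\dots,\R_k$ be mutually centralizing subcategories of $\Z$
which are permuted transitively by $G$. Suppose that each of them
condenses in both $\C$ and $\D$. Put $\C_a=F_N(\R_a)$ and
$\theta_a=\theta[\R_a]$. Then $\theta$ is the product of the $\theta_a$,
and $\theta_a=\theta\cap\C_a$. The only subalgebras of $\theta_a$
invariant under the stabilizer $G_a$ of $\R_a$ are $\one$ and
$\theta_a$.
\end{proposition}

\begin{proof}
For $W\in\R_a$ and $V\in\R_b$ with $a\ne b$, consider the unitary
\[
e_W(F_N(V))=e_V(F_N(W))^{-1}.
\]
The left hand side is natural for all morphisms of $\C$ in the variable
$F_N(V)$, and the right hand side is natural in the variable $F_N(W)$.
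So it extends to natural unitaries $c_{X,Y}:X\otimes Y\to Y\otimes X$
for $X\in\C_a$ and $Y\in\C_b$. They are multiplicative in each variable
and satisfy $c_{Y,X}=c_{X,Y}^{-1}$. For three distinct indices they
satisfy the Yang--Baxter equation, by naturality of $e_W$. They
therefore make
$\Phi(X_1\boxtimes\dots\boxtimes X_k)=X_1\otimes\dots\otimes X_k$ a
unitary tensor functor.

By \eqref{comm}, the subalgebras $\theta_a$ and $\theta_b$ commute with
respect to $c$. So the multiplication
$\theta_1\otimes\dots\otimes\theta_k\to\theta$ is a homomorphism from
the separable algebra $\Phi(\theta_1\boxtimes\dots\boxtimes\theta_k)$.
Its image is the subalgebra generated by the $\theta_a$. This image is
$G$-invariant, and it is not $\one$ by Lemma \ref{nontriv}. Hence the
homomorphism is onto.

To prove that it is injective, put $\X=\bigcap_aF_N(\R_a^\perp)$. This
subcategory is $G$-stable. Since $\R_a$ condenses in $\C$, Lemma
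\ref{perp} shows that $\X\ne\C$. Thus $\theta\cap\X=\one$. We also have
$\C_a\subset F_N(\R_b^\perp)$ for $b\ne a$, so
$\C_a\cap F_N(\R_a^\perp)\subset\X$. Therefore
\begin{equation}\label{indep}
\theta\cap\C_a\cap F_N(\R_a^\perp)=\one .
\end{equation}
Suppose that $\theta'=\theta_{a+1}\otimes\dots\otimes\theta_k$ is
connected. It lies in $F_N(\R_a^\perp)$, so by \eqref{indep} its only
simple summand in common with $\theta_a\cong\bar\theta_a$ is $\one$.
Hence $\theta_a\otimes\theta'$ is connected. By descending induction,
$\theta_1\otimes\dots\otimes\theta_k$ is connected, so it embeds in
$\theta$.

Now let $Y$ be a simple summand of
$\theta_2\otimes\dots\otimes\theta_k\subset\theta$. If
$\theta_1\otimes Y$ has a summand in $\C_1$, then $Y\in\C_1$, and
$Y=\one$ by \eqref{indep}. This proves $\theta\cap\C_1=\theta_1$, and
the other indices follow by transitivity.

Finally, the $k$ translates of a $G_1$-invariant subalgebra
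$\eta\subset\theta_1$ generate a $G$-invariant subalgebra of dimension
$d(\eta)^k$. So $\eta$ is $\one$ or $\theta_1$.
\end{proof}

The relative Drinfeld commutant shows that the pieces generate the
expected categories.

\begin{lemma}\label{generate}
Suppose that $\B=\B_j$ condenses in $\C$. Let $\X$ be a subcategory with
$F_N(\T)\subset\X\subset F_N(\B)$ and $\X\vee F_N(\B^\perp)=\C$. Then
$\X=F_N(\B)$.
\end{lemma}

\begin{proof}
Put $\Psi=\Psi_\X:\Z\to\X'\cap\C$. For a simple $W\in\B$, a morphism
$\Psi(W)\to\one$ commutes with $\X$, and with $F_N(\B^\perp)$ by Lemma
\ref{perp}. It thus commutes with $\C$, and it is a morphism in $\Z$. So
$\Psi$ is fully faithful on $\B$.

Suppose $\X\ne F_N(\B)$. By (B), there are a simple $W\in\Z$ and a
morphism $\Psi(W)\to\one$ not commuting with $F_N(\B)$. Lemma \ref{perp}
gives $W\notin\B^\perp$ and $W\in\T^\perp=\B\vee\B^\perp$. Hence
$W=X\otimes Y$ with simple objects $X\in\B$ and $Y\in\B^\perp$, where
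$X\notin\T$. The simple object $\Psi(X)$ is then a summand of
$\Psi(\bar Y)$. The objects of $\B$ which $\Psi$ maps into
$\Psi(\B^\perp)$ thus form a subcategory strictly containing $\T$, so
they form all of $\B$. Forgetting the half-braidings, we obtain
$\X\subset F_N(\B)\subset F_N(\B^\perp)$. Then $F_N(\B^\perp)=\C$, which
contradicts Lemma \ref{perp}.
\end{proof}

We now return to a general maximal subfactor.

\begin{theorem}\label{main}
Let $N\subset M$ be a maximal subfactor with finite index and finite
depth, and let $\Rep(G)$ be a maximal Tannakian subcategory of its
Drinfeld center. After passing to the dual if necessary, its standard
invariant $(\C,\theta)$ satisfies one of the following.

(I) We have $\C\simeq\Rep(H)$ for a finite group $H$. The algebra
$\theta$ is the algebra of functions on a primitive $H$-set, or it is
$\End(V)$ for an irreducible projective representation $V$ of $H$ and
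has no non-trivial proper invariant subalgebra.

(II) The pair $(\C,\theta)$ is the $G$-equivariantization of a standard
invariant $(\tilde\C,\tilde\theta)$. The $Q$-system $\tilde\theta$ is
the product of subalgebras $\theta_a=\tilde\theta\cap\C_a$,
$1\le a\le k$, which are permuted transitively by $G$. The pair
$(\C_1,\theta_1)$ is of simple type or of diagonal type over a simple
braided fusion category, and $\theta_1$ has no non-trivial proper
subalgebra invariant under its stabilizer in $G$.
\end{theorem}

In case (I), we say that the subfactor is of \emph{group type}. In case
(II) with $k=1$, we have $(\C_1,\theta_1)=(\tilde\C,\tilde\theta)$, and
we call the subfactor \emph{almost simple} or \emph{diagonal} according
to the type of this pair. In case (II) with $k\ge2$, it is of
\emph{product type}.

\begin{proof}
Suppose $\C\simeq\Rep(H)$. Then $\theta$ is a finite dimensional
$C^*$-algebra with an ergodic action of $H$. Its center is an invariant
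subalgebra, so $\theta$ is commutative or is a matrix algebra, and we
have (I). The same holds for the dual. Otherwise, we apply Proposition
\ref{core} and work with $(\tilde\C,\tilde\theta)$, dropping the tildes,
so that $(*)$ holds.

Let $J_N$ and $J_M$ be the $G$-stable sets of those $j$ for which $\B_j$
condenses in $\C$ and in $\D$, respectively. If $O\subset J_M$ is a
$G$-orbit, then Proposition \ref{key} (2) applied to $\B_O$ gives
$J_N\subset O$. The dual statement also holds. Up to duality, we thus
have three cases. In each of them we choose the subcategories $\R_a$ of
Proposition \ref{product}.

\emph{Case 1: $J_N=J_M$ is a single $G$-orbit.} We take the $\B_j$ with
$j$ in this orbit. By (A), $\C_1\simeq(\R_1)_A$ for some $A$. The
$\theta_a$ generate $\C$, and $\theta_a\in F_N(\R_1^\perp)$ for $a\ne1$.
So Lemma \ref{generate} applies to
$\X=\langle\theta_1\rangle\vee F_N(\T)$ and gives $\X=\C_1$. Hence
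$(\C_1,\theta_1)$ is of simple type.

\emph{Case 2: $J_N$ is empty and $J_M$ is not.} The involution
$\sigma_N$ of Lemma \ref{match} commutes with $G$. We take the distinct
subcategories among the $\B_{\{j,\sigma_Nj\}}$, where $j$ runs over one
$G$-orbit in $J_M$. They condense in $\D$. They also condense in $\C$,
since $F_N$ has the same image on $\B_j$ and $\B_{\sigma_Nj}$.

\emph{Case 3: both sets are empty.} Lemma \ref{match} and its dual give
two involutions $\sigma_N$ and $\sigma_M$ commuting with $G$. The set
$J$ is non-empty, and it splits into cycles of the form
\[
j_1,\ j_1'=\sigma_Nj_1,\ j_2=\sigma_Mj_1',\ \dots,\
j_m,\ j_m'=\sigma_Nj_m,\qquad \sigma_Mj_m'=j_1 .
\]
We take the $\B_I$, where $I$ runs over one $G$-orbit of cycles. They
condense on both sides.

In Cases 2 and 3, Lemmas \ref{factor} and \ref{match} show that the
subcategories of $\C$ containing $F_N(\T)$ form the Boolean lattice of
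the sets of $\sigma_N$-pairs. The $\C_a$ correspond to disjoint sets,
and the $\theta_a\in\C_a$ generate $\C$. Therefore
$\langle\theta_1\rangle\vee F_N(\T)=\C_1$. In Case 2, and in Case 3 with
$m=1$, we have $\C_1\simeq\B_j$ for some $j$. This is the simple type
with $A=\one$.

It remains to treat Case 3 with $m\ge2$. Put $\Sc=\B_{j_1}$. Then
$\B_{j_i}\simeq\Sc$ for all $i$, because each of the two involutions
reverses the braiding. The functor $F_N$ identifies
$\B_{\{j_1,\dots,j_m\}}\simeq\Sc^{(m)}$ with $\C_1$. If we restrict the
half-braidings to $\C_1$, then $\B_{j_i}$ becomes $\Sc_i^+$. The
category $\B_{j_i'}$ centralizes $\B_{\{j_1,\dots,j_m\}}$, so it becomes
$\Sc_i^-$. The functor $F_M$ identifies $\B_{j_i'}$ with the reverse of
$\B_{j_{i+1}}$, which gives a braided equivalence
$\phi_i:\Sc_i\to\Sc_{i+1}$. The algebra which (A) attaches to $F_M$ on
$\B_{j_i'}\vee\B_{j_{i+1}}$ is the Longo--Rehren $Q$-system $A_i$ of
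this equivalence.

Let $f_i:F_M(A_i)\to\one$ be the canonical homomorphism, and put
$f=f_1\otimes\dots\otimes f_m$. Then
\[
\hat f:F_N(A_1\otimes\dots\otimes A_m)\to\theta_1
\]
is a homomorphism from a cyclic product. Its image is the subalgebra
generated by the $\theta[\B_{j_i'}\vee\B_{j_{i+1}}]$. This is
$G_1$-invariant, and it is not $\one$ by Lemma \ref{nontriv}. By
Proposition \ref{product}, it equals $\theta_1$. So $(\C_1,\theta_1)$ is
of diagonal type.
\end{proof}

In the diagonal type, the algebra $\Theta_i$ underlying $A_i$ is
connected, so it is a subalgebra of $\theta_1$. When there is no group
to take fixed points by, the theorem takes a particularly short form.

\begin{corollary}
Let $N\subset M$ be a maximal subfactor with finite index and finite
depth whose Drinfeld center has no non-trivial Tannakian subcategory.
Then there is a simple braided fusion category $\Sc$ such that one of
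$\C$, $\D$ is the category $\Sc_A$ arising from $\alpha$-induction for a
commutative $Q$-system $A\in\Sc$, or one of $\theta$, $\gamma$ is a
Longo--Rehren $Q$-system in $\Sc^{(2)}$.
\end{corollary}

\begin{proof}
The center of $\Rep(H)$ contains $\Rep(H)$, so (I) does not occur. We
have $G=\{1\}$ and hence $k=1$. In the diagonal type, maximality gives
$\theta=\Theta_1$. Since $\theta$ generates $\C$, we have $m=2$.
\end{proof}

\section{Supertransitive subfactors and examples}

Burnside proved that a doubly transitive group is affine or almost
simple. The corresponding subfactors are the $2$-supertransitive ones,
those with $\theta=\one\oplus Y$ for a simple object $Y$. They are
maximal, and the condition is unchanged by duality.

\begin{theorem}\label{burnside}
A $2$-supertransitive subfactor with finite index and finite depth is of
group type or almost simple, unless its index is $(5+\sqrt5)/2$ or
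$4+2\sqrt2$.
\end{theorem}

\begin{proof}
Suppose that we are in case (II) of Theorem \ref{main}. Since $Y$ is
simple in $\tilde\C^G$, the group $G$ is transitive on the isomorphism
classes of the non-trivial simple summands of $\tilde\theta$. One of
these lies in $\C_1$, so each lies in some $\C_a$. As
$\tilde\theta\cap\C_a=\theta_a$, we obtain
$d(\theta_1)^k\le1+k(d(\theta_1)-1)$. This forces $k=1$.

Suppose that the type is diagonal. A simple object of $\Sc^{(m)}$ is a
product $X_1\otimes\dots\otimes X_m$ with $X_i\in\Sc_i$. Its
\emph{support} is the set of the $i$ with $X_i\notin\T$. The non-trivial
summands of $\Theta_i$ have support $\{i,i+1\}$. Since $G$ permutes the
legs, all non-trivial summands of $\tilde\theta$ have supports of size
two. If $m\ge3$, then $\Theta_1\otimes\Theta_2$ is connected, so it
embeds in $\tilde\theta$. For a simple $X\in\Sc_1$ outside $\T$, it
contains
\[
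\bar X\otimes\bigl(\phi_1(X)\otimes\overline{\phi_1(X)}\bigr)
\otimes\phi_2\phi_1(X),
\]
which has a summand with support of size three. Therefore $m=2$.

Every $\Theta_1$-module in $\Sc^{(2)}$ is free on an object of the first
leg, by (A) applied to $F_M$ on $\B_{j_1'}\vee\B_{j_2}$. Hence
$\tilde\theta\cong K\otimes\Theta_1$ for some $K\in\Sc_1$. The summands
of $K\subset\tilde\theta$ have supports of size at most one, so $K=\one$
and $\tilde\theta=\Theta_1$.

By transitivity, all non-invertible simple objects of $\Sc$ now have the
same dimension $d$. Let $s$ be their number modulo $\T$. The index is
$1+sd^2$. Decomposing $X\otimes\bar X$ gives $d^2=1+nd$ with an integer
$n\ge1$, so $d$ is irrational and has the Galois conjugate $-1/d$. The
characters of the fusion ring of $\Sc$ which are trivial on $\T$ are
given by the columns of the $S$-matrix. For the column of $Z$, the
squared absolute values of the character, summed over the simple objects
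modulo $\T$, give $(1+sd^2)/d(Z)^2$. (See \cite[Section 2]{BGN} for
$\T=\sVec$.) Applying this to the Galois conjugate of the dimension
character, we find that $1+s/d^2$ equals $1+sd^2$ or $(1+sd^2)/d^2$. The
former is impossible, and the latter gives $s=1$.

Thus $\Sc$ is modular of rank $2$ or super-modular of rank $4$. By
\cite{RSW} and \cite[Section 3]{BGN}, it has the fusion rules of the
Fibonacci category, of its product with $\sVec$, or of $PSU(2)_6$. So
$d=(1+\sqrt5)/2$ or $d=1+\sqrt2$, and the index $1+d^2$ is as stated.
\end{proof}

For example, the Haagerup, Asaeda--Haagerup and extended Haagerup
subfactors \cite{JMS} are almost simple, since subfactors of group type
have integer index. Recall that a subfactor of index above $4$ is
$4$-supertransitive if $\dim\Hom(\one,\theta^{n})$ is $1,2,5,14$ for
$n=1,2,3,4$, as it is for the Temperley--Lieb planar algebra.

\begin{corollary}
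Every $4$-supertransitive finite depth subfactor with finite index
greater than $4$ is almost simple.
\end{corollary}

\begin{proof}
For the algebra of functions on a set with at least five points, the
equality patterns of quadruples give $\dim\Hom(\one,\theta^4)\ge15$. For
$\End(V)$ with $\dim V\ge3$, the permutations of $V^{\otimes3}$ give
$\dim\Hom(\one,\theta^3)\ge6$. So the group type is excluded.

By the proof of Theorem \ref{burnside}, the only other case is
$\tilde\theta=\one\oplus Y$ with $Y=X_1\otimes X_2$, where
$X_i\otimes X_i=\one\oplus X_i\oplus\psi X_i$. Then $Y\otimes Y$
contains $\one$, $X_1$, $Y$ and $\psi Y$. These lie in four different
$G$-orbits, since $G$ preserves dimensions and fixes $Y$. Hence
$\dim\End(Y\otimes Y)\ge4$ in $\C$, whereas $4$-supertransitivity
requires the value $3$.
\end{proof}

We close with examples of the constructions in case (II). The category
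$\Sc=PSU(2)_{10}$ is simple with $\T=\sVec$. The conformal embedding
$SU(2)_{10}\subset SO(5)_1$ gives a commutative $Q$-system $A\in\Sc$,
and $\Sc_A$ is the even part of the $E_6$ subfactor \cite{BEK}. This is
the simple type with $A\ne\one$.

Now let $\Sc$ be the Fibonacci category, with
$\tau\otimes\tau=\one\oplus\tau$ and $d(\tau)=\varphi=(1+\sqrt5)/2$. Let
$G$ be any transitive permutation group of degree $k$, acting on
$(\one\oplus\tau)^{\boxtimes k}\in\Sc^{(k)}$. The components
$\tau\otimes\tau\to\one$ and $\tau\otimes\tau\to\tau$ of the
multiplication of $\one\oplus\tau$ are non-zero. So a subalgebra
containing $\bigotimes_{i\in I}\tau_i$ contains $\tau_i$ for each
$i\in I$. The $Q$-system is therefore $G$-maximal, and its
equivariantization gives a maximal subfactor with index $\varphi^{2k}$.
For $k\ge2$, it is of product type.

Finally, let $B\in\Sc^{(3)}$ be the cyclic product with trivial
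$\phi_i$, and put
\[
\Lambda=\Theta_1\otimes\Theta_2
=\one\oplus\tau_1\tau_2\oplus\tau_2\tau_3\oplus\tau_1\tau_3
\oplus\tau_1\tau_2\tau_3 .
\]
The object $B$ contains $\one$ twice and $\tau_1$ once. Since $B$
underlies a commutative algebra in the center, it is a direct sum of two
connected algebras, each containing $\Lambda$. A dimension count shows
that the simple $\Lambda$-modules are $\Lambda$ and
$\tau_1\otimes\Lambda$. So one summand is $\Lambda$ and the other is
larger, and the cyclic permutation of the legs acts on $\Lambda$.

An invariant subalgebra containing one of the $\tau_i\tau_j$ contains
all three, and it is then $\Lambda$. The object
$\one\oplus\tau_1\tau_2\tau_3$ is not a subalgebra, since
$d(\Lambda)/(1+\varphi^3)=5/2$ is not a Jones index. Thus $\Lambda$ is
$\mathbb{Z}/3$-maximal, and we obtain a maximal subfactor with index
$5\varphi^2$ which is diagonal with $m=3$.

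\end{document}
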